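\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[inline]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{An analytic shift theorem and exponential convergence of $hp$-FEM on subanalytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weighted shift theorem of arbitrary order, with analytic control of the constants, for second order elliptic systems on every bounded subanalytic domain in $\R^d$. Curved edges, tangential contact of faces, cusps, cracks, material interfaces, and mixed boundary conditions are admitted. As a consequence, a conforming $hp$-finite element method with $N$ degrees of freedom converges at the rate $\exp(-bN^{1/(2d)})$ on Lipschitz subanalytic domains and, for scalar Dirichlet problems, on all bounded subanalytic domains.
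\end{abstract}

\keywords{Shift theorem, weighted analytic regularity, corner domains, subanalytic sets, $hp$-FEM}
\subjclass[2020]{35J25, 35B65, 65N30, 32B20}
\maketitle

\section{Introduction}

On a smooth domain, the solution of the Poisson problem obeys the shift theorem
\begin{equation}\label{eq:shift}
f\in H^{s-1}\quad\Longrightarrow\quad u\in H^{s+1}
\end{equation}
for all $s\ge0$. Corners and edges confine (\ref{eq:shift}) to a range $s<s_0$. For the class of Lipschitz domains one has $s_0=1/2$, \cite{Sav,Cos}. For polygons, Melenk and Rojik \cite{MR} obtained the substitute in Besov spaces at $s=s_0$ from an expansion in singularity functions, and they noted that edges in 3D call for other tools. Such results determine the convergence rates on quasi-uniform meshes. To do better one replaces ordinary derivatives with weighted ones. Babu\v ska and Guo \cite{BG1,BG2} showed that planar problems with piecewise analytic data then admit a shift theorem of every order, and that the $hp$-FEM converges exponentially. It is natural to ask whether this holds for \emph{every} piecewise analytic geometry, in particular for the curved solids of 3D applications.

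We give an affirmative answer in every dimension, taking ``piecewise analytic'' to mean subanalytic. No singularity functions are used. The proof has three ingredients:
\begin{enumerate*}[label=(\roman*)]
\item we construct $d$ commuting bi-Lipschitz flows that preserve the domain and have finitely many orbits;
\item we show that the flows and the coefficients continue holomorphically in the flow parameters, uniformly up to the singularities, which makes the solution an analytic function of these parameters;
\item we construct conforming piecewise polynomial approximations on meshes graded toward the boundaries of the orbits.
\end{enumerate*}

Weighted estimates of finite order go back to Kondrat'ev \cite{Kon}; see \cite{Dau,MaR} for domains with edges, and \cite{BMNZ} for isotropic weights on curvilinear polyhedra in any dimension. Isotropic regularity leads to algebraic rates of adaptive approximation, see, e.g., \cite{SS}. Exponential rates in 3D require anisotropic analytic estimates along the edges. After work of Guo and Babu\v ska \cite{GB}, these were established by Costabel, Dauge, and Nicaise \cite{CDN} for straight polyhedra and homogeneous operators with constant coefficients. The rate $\exp(-bN^{1/5})$ was then proved on axiparallel polyhedra in \cite{SSW,SchS}. These are the results closest to ours. All of them presuppose a given local model of the singularities. We know of no earlier analytic regularity or exponential convergence theorem for general piecewise analytic domains in dimension $d\ge3$.

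Our construction rests on two results from Valette's work on Lipschitz triangulations \cite{Val}, and it follows the inductive scheme of that paper. Lipschitz flows along strata originate with Mostowski \cite{Mos} and Parusi\'nski \cite{Par}. Trivializations that are analytic in the parameter appear in \cite{PP}, and cells with holomorphic extensions in \cite{BN}. We need the Lipschitz and the holomorphic property at the same time, and we pass from the first to the second by a Bernstein inequality in the spirit of \cite{RY}. Deducing regularity from analytic dependence on an artificial parameter is a known device, see, e.g., \cite{Ang}.

The generality has a price. Our exponent $1/(2d)$ is smaller than the exponents $1/3$ and $1/5$ known for polygons and axiparallel polyhedra, because we also refine toward smooth faces. We do not address quadrature or the cost of computing the element maps. Finally, the shift theorem covers Neumann conditions on cusps and cracks, but the convergence theorem does not.

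\subsection{Notation}
\subsubsection{Subanalytic sets}
A set or map is called \emph{definable} if it is globally subanalytic, \cite{vdDM}. For a bounded set this is the same as being subanalytic. The class contains all semialgebraic sets, hence all solids bounded by trimmed rational spline patches. It also contains the sets $\{x\in K\,|\,g(x)>0\}$, where $K$ is a compact box and $g$ is analytic near $K$. It is stable under Boolean operations, projections, closure, and differentiation.

We freely use the following facts from \cite{vdDM,YC}. A definable subset of $\R$ is a finite union of points and intervals. The finite members of a definable family have uniformly bounded cardinality. The boundary of a definable subset of $\R^d$ has dimension less than $d$. A definable set is an analytic manifold outside a closed definable set of smaller dimension. A positive definable function of $\delta\in(0,1)$ is bounded below by a power of $\delta$ near $0$. If $S$ is bounded and definable with $\dim S\le d-k$, then its $\delta$-neighborhood $S_\delta$ satisfies $|S_\delta|\lesssim\delta^k$ for $\delta\le1$.

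We identify $\C$ with $\R^2$, write $|z|=\max_j|z_j|$ for parameters $z\in\C^d$, and extend functions given on $\Omega$ by zero.

\subsubsection{Grids}
A \emph{grid} is obtained by cutting the $j$-th axis of $\R^d$ at $0,1,\dots,m_j$, for $j=1,\dots,d$. A \emph{cell} is a product of points and open intervals of these subdivisions. On each open interval we introduce the coordinate
\[
\sigma=\ln\frac{\xi-k}{k+1-\xi}\quad\text{on }(k,k+1),\qquad
\sigma=\ln|\xi|\quad\text{on }(-\infty,0),\qquad
\sigma=\ln(\xi-m_j)\quad\text{on }(m_j,\infty).
\]
For $t\in\R$, the map $\phi_t$ fixes the cut points and acts by $\sigma\mapsto\sigma+t$ on each interval. For $t\in\R^d$ we set $\phi_t(\xi)=(\phi_{t_1}(\xi_1),\dots,\phi_{t_d}(\xi_d))$. The orbits of this group are the cells, and $\Lip\phi_t\le e$ for $|t|\le1$.

\subsection{Setting and main results}
The first result is purely geometric.

\begin{theorem}[Adapted charts]\label{thm:chart}
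Let $\F$ be a finite family of definable functions on $\R^d$ that contains the coordinate functions. There are a grid, a proper, surjective, locally Lipschitz, definable map $\Psi:\R^d\to\R^d$, and a group $(\Phi_t)_{t\in\R^d}$ of homeomorphisms of $\R^d$ with $\Phi_t\circ\Psi=\Psi\circ\phi_t$ such that the following holds for some $C,r>0$.
\begin{enumerate}[label=(\roman*)]
\item On certain $d$-dimensional cells, called \emph{regular}, $\Psi$ is an analytic diffeomorphism onto an open set. These open sets are pairwise disjoint and cover $\R^d$ up to a null set.
\item For $|t|\le1$ and $F\in\F$ one has $\Lip\Phi_t\le C$ and $|F\circ\Phi_t|\le C|F|$ on $\R^d$.
\item For $x$ in the image of a regular cell and $F\in\F$, the maps $t\mapsto D\Phi_t(x)$ and $t\mapsto F(\Phi_t(x))$ have holomorphic extensions $P_z(x)$ and $F_z(x)$ to $|z|<r$, and
\[
|P_z(x)-I|\le C|z|,\qquad |F_z(x)-F(x)|\le C|z|\,|F(x)|.
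\]
\end{enumerate}
\end{theorem}

Let $\Omega\subset\R^d$, $d\ge2$, be bounded, open, and definable, and let $\Gamma_D\subset\partial\Omega$ be closed and definable. The space $H^1_D(\Omega)$ is the closure in $H^1(\Omega;\R^\ell)$ of the functions that vanish near $\Gamma_D$. Sets of dimension at most $d-2$ have capacity zero. We therefore assume, without changing this space, that $\Gamma_D$ is the closure of its $(d-1)$-dimensional part. The \emph{Dirichlet case} is the one in which $\dim(\partial\Omega\setminus\Gamma_D)\le d-2$, so that $H^1_D=H^1_0$.

Write $\D v=(v,\nabla v)$, and let $A$ be a bounded definable matrix function on $\Omega$. Given $f\in L^2(\Omega;\R^{\ell(d+1)})$, we seek $u\in H^1_D(\Omega)$ with
\begin{equation}\label{eq:problem}
a(u,v):=\int_\Omega A\,\D u\cdot\D v=\int_\Omega f\cdot\D v\qquad\forall v\in H^1_D(\Omega).
\end{equation}
We assume that $a$ induces an isomorphism from $H^1_D(\Omega)$ onto its dual. The Poisson, Lam\'e, and Helmholtz equations are examples whenever they are well posed, and the coefficients may jump across subanalytic interfaces.

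From now on, $\Psi$ is the chart constructed in Section~\ref{sec:chart} for a family $\F$ that contains the entries of $A$ and the indicator functions of $\Omega$ and $\Gamma_D$. By (ii), both sets are invariant under $\Phi_t$. Since $\Psi$ is proper, $\Psi^{-1}(\overline\Omega)$ is a union of cells contained in $\widehat Q:=\prod_j[0,m_j]$. The weighted derivatives $Z^\alpha v$ are defined on the image of each regular cell, in the sense of distributions, by
\[
(Z^\alpha v)\circ\Psi=\partial_\sigma^\alpha(v\circ\Psi).
\]

\begin{theorem}[Shift theorem of arbitrary order]\label{thm:shift}
There are $C,\rho_0>0$ with the following property. If $n\in\mathbb N_0$ and $Z^\alpha f\in L^2(\Omega)$ for $|\alpha|\le n$, then the solution of (\ref{eq:problem}) satisfies $Z^\alpha u\in H^1_D(\Omega)$ for $|\alpha|\le n$, and
\begin{equation}\label{eq:main}
\sum_{|\alpha|\le n}\frac{\rho^{|\alpha|}}{\alpha!}\|Z^\alpha u\|_{H^1(\Omega)}
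\le C\sum_{|\alpha|\le n}\frac{\rho^{|\alpha|}}{\alpha!}\|Z^\alpha f\|_{L^2(\Omega)},\qquad 0<\rho\le\rho_0 .
\end{equation}
The constants do not depend on $n$.
\end{theorem}

\begin{corollary}[Weighted analytic regularity]\label{cor:analytic}
Let $f$ be analytic near $\overline\Omega$, or let its components belong to $\F\cap L^2(\Omega)$. Then there is $C>0$ such that
\[
\|Z^\alpha u\|_{H^1(\Omega)}\le C^{|\alpha|+1}\alpha!\qquad\forall\alpha\in\mathbb N_0^d .
\]
\end{corollary}

\begin{remark}\rm
A model for a regular cell is the map $\Psi(\xi)=(\xi_1,\xi_1\xi_2,\xi_1\xi_2\xi_3)$ of the unit cube onto a tetrahedron. Near $\xi=0$, the fields $Z_1,Z_2,Z_3$ behave like $x\cdot\nabla$, $x_2\partial_2+x_3\partial_3$, and $x_3\partial_3$. Thus the derivative along the edge $x_2=x_3=0$ is weighted only by the distance to the vertex. This is the anisotropy required for exponential convergence.
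\end{remark}

For $L\ge2$, subdivide each interval $[k,k+1]$ at the points $k+2^{-i}$ and $k+1-2^{-i}$, $1\le i\le L$. Products of the resulting intervals are called \emph{elements}. Let $S^p_L$ consist of those $v\in H^1_D(\Omega)$ for which $v\circ\Psi$ is a polynomial of degree at most $p$ in each variable on every element of every regular cell in $\Psi^{-1}(\Omega)$. These spaces are nested in $L$ and $p$, and $\dim S^p_L\lesssim(Lp)^d$.

\begin{theorem}[Exponential convergence]\label{thm:hp}
Let $a$ be coercive on $H^1_D(\Omega)$, and let $f$ be bounded and as in Corollary~\ref{cor:analytic}. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $\ell=1$, and we are in the Dirichlet case;
\item $\ell=1$, and $\Omega$ is Lipschitz;
\item $\Omega$ is Lipschitz, and $\mathcal H^{d-1}(\Gamma_D\cap B_r(x))\gtrsim r^{d-1}$ for $x\in\Gamma_D$, $r\le1$. (This includes the pure Dirichlet and Neumann problems.)
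\end{enumerate}
Then there are $b,C>0$ such that the Galerkin approximation $u^p_L\in S^p_L$ satisfies
\[
\|u-u_L^p\|_{H^1(\Omega)}\le Ce^{-b\min\{L,p\}}\qquad\text{for all }L\ge2,\ p\ge1.
\]
In particular, for $p=L$ and $N=\dim S^L_L$, the error is at most $C\exp(-b'N^{1/(2d)})$ with some $b'>0$.
\end{theorem}

Theorem~\ref{thm:chart} is proved in Section~\ref{sec:chart}, Theorem~\ref{thm:shift} and Corollary~\ref{cor:analytic} in Section~\ref{sec:shift}, and Theorem~\ref{thm:hp} in Section~\ref{sec:hp}. Section~\ref{sec:maxwell} treats Maxwell's equations.

\section{Construction of the chart}\label{sec:chart}
\subsection{A recap of subanalytic geometry}
A \emph{term} is a function on $\R^d$ built from the coordinates and real constants by finitely many of the following operations: sums; products; $s\mapsto1/s$ (with $1/0=0$); $s\mapsto s^{1/k}$ (set to $0$ for $s\le0$); and substitution into a function that is analytic near $[-1,1]^k$ and is set to $0$ outside this cube. The intermediate functions are its \emph{subterms}.

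\begin{proposition}\label{prop:recap}
Let $F:\R^d\to\R$ be definable, and let $S\subset\R^d$ be definable with empty interior.
\begin{enumerate}[label=(\roman*)]
\item There are finitely many terms such that at each point $F$ agrees with one of them.
\item There are a finite definable partition of $\R^d$ and finitely many definable sets $W_i$ such that on each part either $F=0$ or $|F|\sim\prod_i\dist(\cdot,W_i)^{r_i}$, with rational exponents depending on the part.
\item There are closed definable sets $E_0\subset\dots\subset E_m$, $m\ge1$, and unit vectors $\nu_0,\dots,\nu_{m-1}$ such that $S\subset\bigcup_k\partial E_k$ and, for each $k<m$, both $E_k$ and $E_{k+1}$ are subgraphs, in the direction $\nu_k$, of Lipschitz functions on $\nu_k^\perp$.
\end{enumerate}
\end{proposition}

Item (i) is \cite[Cor.~2.15]{DMM}. Items (ii) and (iii) are due to Valette \cite{Val}; see also \cite[Chap.~3]{Val2}. The sets $\partial E_k$ form what is called there a regular system of hypersurfaces.

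We also use an elementary gluing principle. If a map on $\R^d$ is $K$-Lipschitz on each of finitely many closed sets covering $\R^d$, then it is $K$-Lipschitz. To see this, follow a segment to its last point in a set containing the initial point, and repeat with the remaining sets.

\subsection{Holomorphic continuation along the flow}
\begin{lemma}\label{lem:bernstein}
Let $(g_a)_a$ be a definable family of holomorphic functions on $\{z\in\C^d\,|\,|z|<r\}$. There is $C$, independent of $a$, such that
\[
\sup_{|z|\le r/2}|g_a(z)|\le C\sup_{t\in\R^d,\ |t|<r}|g_a(t)| .
\]
\end{lemma}

\begin{proof}
We may treat one variable at a time, with the others as parameters. So let $d=1$ and, after scaling, $r=1$. Constant members need no argument. The level sets of the other members are discrete and definable, hence finite, and they have at most $\nu$ points for some fixed $\nu$. These members are thus $\nu$-valent.

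By Cartwright's theorem \cite[Thm.~2.3]{Hay}, a $\nu$-valent function $g=\sum c_kz^k$ on the unit disc satisfies
\[
|g(z)|\le C_\nu(1-|z|)^{-2\nu}\max_{k\le\nu}|c_k|.
\]
Normalized by $\max_{k\le\nu}|c_k|=1$, our functions are therefore uniformly bounded on $|z|\le1/2$, and they form a normal family whose limits are nonzero. No limit vanishes on $[-1/2,1/2]$. Hence their suprema over this interval are bounded below.
\end{proof}

\begin{definition}
Let $Q$ be a $d$-dimensional cell. A function $g:Q\to\R$ is \emph{tame} if, for some $r>0$, there is a definable function $\hat g(\xi,z)$ on $Q\times\{|z|<r\}$ that is holomorphic in $z$ and satisfies $\hat g(\xi,t)=g(\phi_t\xi)$ for real $t$. It is \emph{moderate} if $|g\circ\phi_t|\le C|g|$ for $|t|\le1$.
\end{definition}

\begin{lemma}\label{lem:tame}
\begin{enumerate}[label=(\roman*)]
\item Tame functions are analytic and form an algebra containing the coordinates $\xi_j$.
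\item If $g$ is tame and moderate, then $|\hat g(\xi,z)-g(\xi)|\le C|z|\,|g(\xi)|$ for small $|z|$, uniformly in $\xi$. Either $g\equiv0$, or $g$ has no zero. In the latter case $1/g$ and $|g|^{1/k}$ are tame.
\item If $g_1,\dots,g_k$ are tame with values in $[-1,1]$ and $\psi$ is analytic near $[-1,1]^k$, then $\psi(g_1,\dots,g_k)$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (i):} Only the coordinates need comment. On $(k,k+1)$, with $s=\xi_j-k$, the extension is $k+se^{z_j}/(1-s+se^{z_j})$. The denominator has positive real part for $|z_j|<1$, and the exponential is definable on bounded discs. On the half-lines the extension is affine in $e^{z_j}$.

\emph{Proof of (ii):} Lemma~\ref{lem:bernstein} gives $|\hat g(\xi,z)|\le C|g(\xi)|$ for small $|z|$, and the Schwarz lemma gives the estimate. The alternative follows from moderateness, as $Q$ is a single orbit. If $g$ has no zero, then $|\hat g(\xi,z)/g(\xi)-1|\le1/2$ on a fixed smaller polydisc. There the reciprocal and the principal root are holomorphic and definable.

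\emph{Proof of (iii):} The same two lemmas give $|\hat g_i(\xi,z)-g_i(\xi)|\le C|z|$. The function $\psi$ has a definable holomorphic extension to a small complex box around $[-1,1]^k$.
\end{proof}

\subsection{The induction}
We prove Theorem~\ref{thm:chart} together with the following description of the metric in the chart.

\begin{proposition}\label{prop:metric}
The chart can be chosen such that $F\circ\Psi$ is tame on every regular cell for every $F\in\F$, and such that the following holds. To each open interval $I$ of the $j$-th axis belongs a continuous function $w_{j,I}\ge0$ of $\xi_1,\dots,\xi_{j-1}$. We abbreviate it by $w_j$ when $\xi_j\in I$.
\begin{enumerate}[label=(\alph*)]
\item $w_{j,I}\circ\phi_t\le Cw_{j,I}$ for $|t|\le1$.
\item If $\xi$ and $\tilde\xi$ differ only in the $j$-th coordinate and $\xi_j,\tilde\xi_j\in\overline I$, then $|\Psi(\xi)-\Psi(\tilde\xi)|\le Cw_{j,I}(\xi)|\xi_j-\tilde\xi_j|$.
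\item Two points have the same image if and only if they are joined by finitely many segments as in (b) on which $w_{j,I}=0$.
\item The regular cells are the $d$-dimensional cells on which all $w_j$ are positive. There $|D\Psi\,\zeta|\sim\sum_jw_j|\zeta_j|$ for $\zeta\in\R^d$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:chart} and Proposition~\ref{prop:metric}]
We use induction on $d$. For $d=0$ there is nothing to prove.

\emph{Step 1 (the sets to be preserved):} Represent each $F\in\F$ by terms $T$, using Proposition~\ref{prop:recap}(i). Let $\F^+$ consist of $\F$, these terms, and all their subterms. Let $\mathcal W$ be the finite family consisting of
\begin{itemize}
\item the sets $\{F=T\}$ for $F\in\F$ and its terms $T$,
\item the sets $\{|T|\le1\}$ for $T\in\F^+$,
\item the parts and the sets $W_i$ of Proposition~\ref{prop:recap}(ii) for every member of $\F^+$.
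\end{itemize}
Apply Proposition~\ref{prop:recap}(iii) to $S=\bigcup_{W\in\mathcal W}\partial W$, and put $H_k=\partial E_k$ and $m_d=m$.

\emph{Step 2 (straightening):} Let $G_0:\R^{d-1}\to H_0$ be the graph parametrization. Define $G_{k+1}(y)=G_k(y)+\tau_k(y)\nu_k$, with $\tau_k\ge0$, to be the point at which the line through $G_k(y)$ in the direction $\nu_k$ meets $H_{k+1}$. The projections of $H_k$ and $H_{k+1}$ onto $\nu_k^\perp$ are bi-Lipschitz. Hence each $G_k$ is a definable bi-Lipschitz map onto $H_k$, and each $\tau_k$ is Lipschitz. Set $\eta_0=0$, $\eta_{k+1}=\eta_k+\tau_k$, and
\[
\Theta(y,h)=\begin{cases}
G_0(y)+h\nu_0,& h\le0,\\
G_k(y)+(h-\eta_k(y))\nu_k,&\eta_k(y)\le h\le\eta_{k+1}(y),\\
G_m(y)+(h-\eta_m(y))\nu_{m-1},& h\ge\eta_m(y).
\end{cases}
\]
Number these closed \emph{bands} from $-1$ to $m$. They are mapped in a bi-Lipschitz way onto $E_0$, $E_{k+1}\setminus\operatorname{int}E_k$, and $\R^d\setminus\operatorname{int}E_m$, respectively.

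Suppose that $(y,h)$ lies in band $k$ and that $x=\Theta(y,h)$ also lies in the image of band $l>k$. Since the sets $E_i$ are nested, $x\in H_{k+1}\cap\dots\cap H_l$. It follows that $h=\eta_{k+1}(y)$ and $\tau_i(y)=0$ for $k<i<l$, so $(y,h)$ lies in band $l$ as well. Thus $\Theta$ is bijective. By the gluing principle, $\Theta$ and $\Theta^{-1}$ are Lipschitz.

\emph{Step 3 (definition of $\Psi$):} Apply the induction hypothesis in $\R^{d-1}$ to the coordinates, the components of all $G_k$, all $\tau_k$, and the indicator functions of the sets $G_k^{-1}(W)$, $W\in\mathcal W$. Call the resulting chart and flow $\Psi'$ and $\Phi'$.

Put $\tau_I=\tau_k$ for $I=(k,k+1)$, and $\tau_I=1$ for the two half-lines. Let $\eta(y,\cdot)$ be the continuous function with $\eta(y,0)=0$ and slope $\tau_I(y)$ on $I$. Then $\eta(y,k)=\eta_k(y)$, and $\eta(\cdot,s)$ is Lipschitz uniformly in $s$. Define
\begin{equation}\label{eq:psi}
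\Psi(\xi',\xi_d)=\Theta\big(y,\eta(y,\xi_d)\big),\quad y=\Psi'(\xi'),\qquad w_{d,I}=\tau_I\circ\Psi' ,
\end{equation}
and keep the weights of $\Psi'$ for $j<d$. The map $\Psi$ is definable, proper, and onto.

Properties (a) and (b) follow from the induction hypothesis and (\ref{eq:psi}), and (b) shows that $\Psi$ is locally Lipschitz. Two points have the same image if and only if they have the same $y$ and the same value of $\eta(y,\xi_d)$. The latter means that $\tau_I(y)=0$ for every $I$ that meets the open interval between their last coordinates. This proves (c).

\emph{Step 4 (the flow):} We first record an estimate. Let $y\mapsto\bar y$ be a Lipschitz map of $\R^{d-1}$, and let $s\mapsto\bar s$ be a Lipschitz map of $\overline I$ into itself. If $\tau_I(\bar y)\lesssim\tau_I(y)$, then for all $y'$ and all $s,s'\in\overline I$,
\begin{equation}\label{eq:band}
|\eta(\bar y,\bar s)-\eta(\bar y',\bar s')|\lesssim|y-y'|+\tau_I(y)|s-s'|\lesssim|y-y'|+|\eta(y,s)-\eta(y',s')| .
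\end{equation}
Both inequalities follow by changing one argument of $\eta$ at a time.

For $t=(t',t_d)$ and $y_t=\Phi'_{t'}(y)$, define
\[
\Phi_t\big(\Theta(y,\eta(y,s))\big)=\Theta\big(y_t,\eta(y_t,\phi_{t_d}s)\big).
\]
This is well defined, since $\tau_I(y)=0$ implies $\tau_I(y_t)=0$ and $\phi_{t_d}$ preserves each $I$. We have $\Phi_t\circ\Psi=\Psi\circ\phi_t$, so the maps $\Phi_t$ form a group. For $|t|\le1$ we have $\tau_I(y_t)\lesssim\tau_I(y)$. By (\ref{eq:band}), the map $\Theta^{-1}\Phi_t\Theta$ is then uniformly Lipschitz on each band. Gluing gives $\Lip\Phi_t\le C$. The same bound holds for the inverse $\Phi_{-t}$.

\emph{Step 5 (proof of (ii)):} Let $W\in\mathcal W$. If $x=G_k(y)$, then $\Phi_t(x)=G_k(y_t)$, and $G_k^{-1}(W)$ is invariant under $\Phi'$. If $x$ lies on no $H_k$, then its orbit is connected and meets no $H_k$, so it does not meet $\partial W$. In both cases $\Phi_t(x)\in W$ if and only if $x\in W$.

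Consequently, $\dist(\Phi_t(x),W)\sim\dist(x,W)$ for $|t|\le1$. The partitions of Proposition~\ref{prop:recap}(ii) are invariant too. Therefore
\begin{equation}\label{eq:moderate}
|T\circ\Phi_t|\le C|T|\qquad\text{for }|t|\le1,\ T\in\F^+ .
\end{equation}

\emph{Step 6 (proof of (i) and (d)):} Define regular cells as in (d). By (a), each $w_j$ is either positive or identically zero on a $d$-dimensional cell. On a regular cell $Q'\times(k,k+1)$ we have
\[
\Psi=G_k\circ\Psi'+(\xi_d-k)\,(\tau_k\circ\Psi')\,\nu_k ,
\]
and there are similar formulas for the half-lines. Since $Q'$ is regular, the components of $\Psi$ are tame, and hence analytic.

The differential of $\eta(y,\xi_d)$ is $\tau_I(y)\,d\xi_d+O(|dy|)$, and $\Theta$ is bi-Lipschitz. This gives (d) by induction. By (c), a point of a regular cell is the only point with its image. On any other $d$-dimensional cell, $\Psi$ is independent of one variable by (b). So all cells that are not regular are mapped onto null sets, and (i) follows.

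\emph{Step 7 (tameness):} Fix a regular cell $Q$; its image is a single orbit. We show that $T\circ\Psi$ is tame on $Q$ for each of our terms and subterms $T$, by induction on the construction of $T$. Coordinates were treated in Step~6. Sums and products are covered by Lemma~\ref{lem:tame}(i).

Reciprocals and roots are covered by (\ref{eq:moderate}) and Lemma~\ref{lem:tame}(ii), because the argument has constant sign on $Q$. Next consider $\psi(T_1,\dots,T_k)$. The sets $\{|T_i|\le1\}$ are invariant. Hence either the term vanishes on $\Psi(Q)$ or Lemma~\ref{lem:tame}(iii) applies.

Finally, the sets $\{F=T\}$ are invariant, so $F$ agrees with a single term on $\Psi(Q)$. Thus $F\circ\Psi$ is tame.

\emph{Step 8 (proof of (iii)):} The assertion about $F$ follows from Step~7, (\ref{eq:moderate}), and Lemma~\ref{lem:tame}(ii). For $x=\Psi(\xi)$ put
\[
P_z(x)=\partial_z\hat\Psi(\xi,z)\,\big(\partial_z\hat\Psi(\xi,0)\big)^{-1}.
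\]
This is a definable family of holomorphic matrix functions with $P_0=I$. On $Q$, the map $\phi_t$ is a translation in $\sigma$. The chain rule therefore gives $P_t(x)=D\Phi_t(x)$ for real $t$, and this is bounded by Step~4. Lemma~\ref{lem:bernstein} and the Schwarz lemma complete the proof.
\end{proof}

\section{The shift theorem}\label{sec:shift}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
\emph{Step 1 (transformed problem):} The bi-Lipschitz maps $\Phi_t$ preserve $\Omega$ and $\Gamma_D$. Hence $T_tv:=v\circ\Phi_t$ defines an automorphism of $H^1_D(\Omega)$. For small $|t|$ we have $J_t:=\det P_t>0$ and
\begin{equation}\label{eq:B}
(\D v)\circ\Phi_t=B_t\,\D(T_tv),
\end{equation}
where $B_t$ acts as the identity on $v$ and as $P_t^{-\top}$ on the gradient of each component. A change of variables in (\ref{eq:problem}) gives
\begin{equation}\label{eq:transformed}
\int_\Omega J_tB_t^\top(A\circ\Phi_t)B_t\,\D(T_tu)\cdot\D v=\int_\Omega J_tB_t^\top(f\circ\Phi_t)\cdot\D v\qquad\forall v\in H^1_D(\Omega).
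\end{equation}
We write this as $\mathcal A(t)T_tu=\mathcal B(t)(f\circ\Phi_t)$.

By Theorem~\ref{thm:chart}(iii), the matrices in (\ref{eq:transformed}) extend holomorphically to a fixed polydisc, with bounds that are uniform for almost all $x\in\Omega$. Cauchy's estimates give expansions in the operator norms,
\[
\mathcal A(t)=\sum_\beta\mathcal A_\beta t^\beta,\qquad \mathcal B(t)=\sum_\beta\mathcal B_\beta t^\beta,\qquad\|\mathcal A_\beta\|+\|\mathcal B_\beta\|\le Cr_0^{-|\beta|},
\]
for some $r_0>0$. Since $\mathcal A_0$ is invertible, $\mathcal A(t)^{-1}$ is analytic near $t=0$.

\emph{Step 2 (differentiability):} On a regular cell, $f\mapsto f\circ\Phi_t$ is the translation group in $L^2(\R^d,\omega\,d\sigma)$, where $\omega=|\det\partial_\sigma\Psi|$. The weight is continuous, and
\begin{equation}\label{eq:omega}
\omega(\sigma+t)\sim\omega(\sigma)\qquad\text{for }|t|\le1
\end{equation}
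because $\Phi_t$ is bi-Lipschitz. The group is thus strongly continuous, and its generators are the weak derivatives $\partial_{\sigma_j}$.

By hypothesis, $t\mapsto f\circ\Phi_t$ is therefore of class $C^n$ with values in $L^2(\Omega)$, with Taylor coefficients $f_\alpha=Z^\alpha f/\alpha!$. By Step~1, $t\mapsto T_tu$ is of class $C^n$ near $0$ with values in $H^1_D(\Omega)$. Testing on a regular cell identifies its Taylor coefficients as $u_\alpha=Z^\alpha u/\alpha!$.

\emph{Step 3 (estimate):} For $|\alpha|\le n$, the Leibniz rule gives
\[
\mathcal A_0u_\alpha=-\sum_{0\ne\beta\le\alpha}\mathcal A_\beta u_{\alpha-\beta}+\sum_{\beta\le\alpha}\mathcal B_\beta f_{\alpha-\beta}.
\]
Take norms, multiply by $\rho^{|\alpha|}$, and sum. For $\rho\le r_0/2$ we have $\sum_{\beta\ne0}(\rho/r_0)^{|\beta|}\le C\rho$, and so
\[
\sum_{|\alpha|\le n}\rho^{|\alpha|}\|u_\alpha\|_{H^1}\le C\rho\sum_{|\alpha|\le n}\rho^{|\alpha|}\|u_\alpha\|_{H^1}+C\sum_{|\alpha|\le n}\rho^{|\alpha|}\|f_\alpha\|_{L^2}.
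\]
Here $C$ does not depend on $n$ or $\rho$. For small $\rho$ the first term on the right can be absorbed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
If the components of $f$ belong to $\F$, then Theorem~\ref{thm:chart}(iii) and Cauchy's estimates give $|Z^\alpha f|\le C^{|\alpha|+1}\alpha!\,|f|$.

Now let $f$ be analytic near $\overline\Omega$. Theorem~\ref{thm:chart}(iii), applied to the coordinates, shows that the extension of $t\mapsto\Phi_t(x)$ stays within $C|z|$ of $x\in\Omega$. Hence $t\mapsto f(\Phi_t(x))$ has a bounded extension to a fixed polydisc, and $|Z^\alpha f|\le C^{|\alpha|+1}\alpha!$.

In both cases the right-hand side of (\ref{eq:main}) is bounded in $n$ for small $\rho$.
\end{proof}

\section{Exponential convergence}\label{sec:hp}
Away from the boundaries of the cells, Corollary~\ref{cor:analytic} yields good polynomial approximations. Near these boundaries $\Psi$ degenerates, and an ordinary interpolant need not have finite energy. We therefore first replace $u$ with a Lipschitz function that is constant in the normal variable near each face of the grid.

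\subsection{Flattening near the faces of the grid}
\begin{lemma}\label{lem:flatten}
There are $c,C>0$ such that for every $\delta\in(0,1)$ there is a map $R:\R^d\to\R^d$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\Lip R\le C$ and $|R(x)-x|\le C\delta$;
\item $|\{x\in B\,|\,R(x)\ne x\}|\le C_B\delta$ for every bounded set $B$, with $C_B$ independent of $\delta$;
\item on $\widehat Q$, the map $R\circ\Psi$ is locally independent of $\xi_j$ where $\dist(\xi_j,\mathbb Z)<c\delta$, for each $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the induction of Section~\ref{sec:chart} and use its notation.

\emph{Step 1 (the last variable):} Let $\gamma_\epsilon$ be the odd continuous function that vanishes on $[0,\epsilon]$, is affine on $[\epsilon,2\epsilon]$, and is the identity on $[2\epsilon,\infty)$. Put $\kappa_{-1}(y,h)=h$ and, for $k=0,\dots,m$,
\[
a_k(y)=\kappa_{k-1}(y,\eta_k(y)),\qquad\kappa_k=a_k+\gamma_{2^k\delta}(\kappa_{k-1}-a_k).
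\]
The function $\kappa_{k-1}(y,\cdot)$ is $2^k$-Lipschitz. Hence $\kappa_k(y,\cdot)$ is constant on $\{|h-\eta_k(y)|\le\delta\}$, and later steps preserve this.

Thus $\kappa:=\kappa_m$ is Lipschitz in $(y,h)$ uniformly in $\delta$, and it is constant in $h$ on each of these intervals. Moreover, $|\kappa-h|\le C\delta$, and $\kappa=h$ unless $|h-\eta_k(y)|\le C\delta$ for some $k$.

\emph{Step 2 (definition of $R$):} Let $R'$ be the map for $\Psi'$ with parameter $c_0\delta$, and write $\bar y=R'(y)$. We choose $c_0$ so small that $|\tau_k(\bar y)-\tau_k(y)|\le\delta/2$ for all $k$ and $y$. Define
\[
R\big(\Theta(y,\eta(y,s))\big)=\Theta\big(\bar y,\kappa(\bar y,\eta(\bar y,s))\big).
\]
Split band $k$, $0\le k<m$, into two closed sets according to whether $\tau_k(y)\le\delta/2$ or $\tau_k(y)\ge\delta/2$.

On the first set, $\tau_k(\bar y)\le\delta$. The right-hand side is then independent of $s\in[k,k+1]$ and Lipschitz in $y$. In particular, $R$ is well defined. On the second set, $\tau_k(\bar y)\le2\tau_k(y)$, so (\ref{eq:band}) applies with $\bar s=s$. It also applies on the two unbounded bands. Gluing gives $\Lip R\le C$.

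\emph{Step 3 (remaining properties):} The bound for $|R(x)-x|$ follows from the corresponding bounds for $R'$ and $\kappa$. The point $\Theta(y,h)$ is fixed unless $R'(y)\ne y$ or $|h-\eta_k(y)|\le C\delta$ for some $k$. This gives (ii).

The map $R\circ\Psi$ depends on $\xi'$ only through $R'(\Psi'(\xi'))$, which gives (iii) for $j<d$. On $\widehat Q$ the slopes $\tau_I(\bar y)$ are bounded. So $|\xi_d-k|<c\delta$ implies $|\eta(\bar y,\xi_d)-\eta_k(\bar y)|\le\delta$, which gives (iii) for $j=d$.
\end{proof}

\subsection{A quasi-interpolation operator}
Consider the geometric mesh on $[k,k+1]$. We call its two outermost intervals \emph{terminal}. For an interval $I$ of the mesh, let $\widetilde I$ be the union of the nonterminal intervals of this mesh that touch $I$. Then $|\widetilde I|\sim|I|$.

Let $P_I$ be the $L^2(I)$-projection onto the polynomials of degree $p$. For each interior node $a$, fix an adjacent nonterminal interval $I(a)$. Define the continuous piecewise polynomial $\pi U$ as follows:
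\begin{itemize}
\item at an interior node, $(\pi U)(a)=(P_{I(a)}U)(a)$;
\item on a nonterminal interval $I$, the function $\pi U-P_IU$ is affine;
\item on a terminal interval, $\pi U$ is constant.
\end{itemize}
Then $\pi U|_I$ depends only on $U|_{\widetilde I}$, and $\pi$ reproduces constants. If $I$ is nonterminal and $U$ is a polynomial of degree $p$ on $\widetilde I$, then $\pi U=U$ on $I$.

The inverse estimate $\|P_IU\|_{L^\infty(I)}\lesssim p|I|^{-1/2}\|U\|_{L^2(I)}$ gives $\|\pi U\|_{L^q(I)}\lesssim p\|U\|_{L^q(\widetilde I)}$ for $q\in\{2,\infty\}$. Subtracting the mean of $U$ over $\widetilde I$ and using the inequalities of Markov and Poincar\'e, we get $\|(\pi U)'\|_{L^q(I)}\lesssim p^3\|U'\|_{L^q(\widetilde I)}$.

On each closed unit cube of the grid, let $\Pi$ be the tensor product of these operators. For an element $K=\prod I_j$ and $\widetilde K=\prod\widetilde I_j$ we obtain
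\begin{equation}\label{eq:stab}
\|\Pi U\|_{L^q(K)}\lesssim p^d\|U\|_{L^q(\widetilde K)},\qquad
\|\partial_j\Pi U\|_{L^q(K)}\lesssim p^{d+2}\|\partial_jU\|_{L^q(\widetilde K)},\qquad q\in\{2,\infty\}.
\end{equation}
The second estimate involves only the derivative $\partial_j$. This matters because the weights $w_j$ can be of very different size.

\subsection{Proof of Theorem~\ref{thm:hp}}
By C\'ea's lemma and the nestedness of the spaces, it suffices to find an integer $\mu$ and, for large $L$ and $p=\mu L$, a function $v_h\in S^p_L$ with $\|u-v_h\|_{H^1(\Omega)}\lesssim e^{-bL}$. The value of $b>0$ may decrease from line to line. By Proposition~\ref{prop:metric}(d), on a regular cell and for $V=v\circ\Psi$,
\begin{equation}\label{eq:grad}
|\det D\Psi|\sim\prod_jw_j,\qquad|\nabla v|\circ\Psi\sim\sum_j|\partial_jV|/w_j .
\end{equation}

\emph{Step 1 (a flat Lipschitz approximation):} Let $\Lambda=2^{L/4}$, and let $v$ be given by Lemma~\ref{lem:lipschitz} in the appendix. Take $R$ from Lemma~\ref{lem:flatten} with $c\delta=2^{2-L}$, and put $v_1=v\circ R$. Then $\|v_1\|_{W^{1,\infty}}\lesssim\Lambda$. For large $L$ we have $C\delta<1/\Lambda$, so $v_1=0$ on $\Gamma_D$. Since $v_1=v$ in $\Omega$ outside a set of measure $O(\delta)$,
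\begin{equation}\label{eq:v1}
\|u-v_1\|_{H^1(\Omega)}\lesssim\Lambda^{-b}+\Lambda\delta^{1/2}\lesssim e^{-bL}.
\end{equation}

The function $V_1=v_1\circ\Psi$ is independent of $\xi_j$ on each terminal interval together with its neighbor. Hence the trace of $\Pi V_1$ on a face of a unit cube is obtained by applying the lower-dimensional operator to the trace of $V_1$. Consequently, $V_h:=\Pi V_1$ is continuous on $\widehat Q$ and vanishes on every closed cell on which $V_1$ vanishes. In particular, $V_h=0$ on $\Psi^{-1}(\Gamma_D)$.

\emph{Step 2 (conformity):} We claim that on every unit cube, regular or not,
\begin{equation}\label{eq:Vh}
|\partial_jV_h|\lesssim p^{d+2}\Lambda\,w_j .
\end{equation}
Let $\xi$ lie in the interior of an element $K$. If $I_j$ is terminal, then $\partial_jV_h(\xi)=0$. Otherwise let $\tilde\xi\in\widetilde K$. Define $\xi^*$ by $\xi^*_i=\xi_i$ if $I_i$ is terminal, and $\xi_i^*=\tilde\xi_i$ if not. By the flatness of $V_1$ and Proposition~\ref{prop:metric}(b), for almost every $\tilde\xi$,
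\[
|\partial_jV_1(\tilde\xi)|=|\partial_jV_1(\xi^*)|\lesssim\Lambda w_j(\xi^*).
\]
We have $\xi^*=\phi_t\xi$ with $|t|\le C$. Hence $w_j(\xi^*)\lesssim w_j(\xi)$ by Proposition~\ref{prop:metric}(a), and (\ref{eq:stab}) with $q=\infty$ proves the claim.

By continuity, (\ref{eq:Vh}) shows that $V_h$ is constant along every segment in the direction $j$ on which $w_{j,I}=0$. By Proposition~\ref{prop:metric}(c), $V_h$ is constant on the fibers of $\Psi$ over $\overline\Omega$. Since $\Psi^{-1}(\overline\Omega)$ is compact, $V_h=v_h\circ\Psi$ there for some $v_h\in C(\overline\Omega)$.

On the images of the regular cells, (\ref{eq:grad}) gives $|\nabla v_h|\lesssim p^{d+2}\Lambda$. Their complement is a definable null set, which meets almost every line parallel to an axis in finitely many points. Therefore
\begin{equation}\label{eq:vh}
\|v_h\|_{W^{1,\infty}(\Omega)}\lesssim p^{d+2}\Lambda .
\end{equation}
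As $v_h=0$ on $\Gamma_D$, the componentwise truncations $\operatorname{sign}(v_h)(|v_h|-\epsilon)_+$ vanish near $\Gamma_D$. They converge to $v_h$ in $H^1(\Omega)$ as $\epsilon\to0$. Thus $v_h\in S^p_L$.

\emph{Step 3 (outer elements):} Let $\Omega_{\rm out}$ be the part of $\Omega$ covered by the images of elements with a terminal factor. Since $\Psi$ is Lipschitz on $\widehat Q$, we have $|\Omega_{\rm out}|\lesssim2^{-L}$. By (\ref{eq:v1}) and (\ref{eq:vh}),
\[
\|u-v_h\|_{H^1(\Omega_{\rm out})}\le\|u-v_1\|_{H^1(\Omega)}+\|v_1-v_h\|_{H^1(\Omega_{\rm out})}\lesssim e^{-bL}+p^{d+2}2^{-L/4}.
\]

\emph{Step 4 (inner elements):} Let $K$ be an element without terminal factor in a regular cell of $\Psi^{-1}(\Omega)$, and let $U=u\circ\Psi$. On $K$ we write
\[
U-V_h=(U-\Pi U)+\Pi(U-V_1).
\]
By Proposition~\ref{prop:metric}(a), each $w_j$ is comparable to a constant on $\widetilde K$. So (\ref{eq:grad}) and (\ref{eq:stab}) with $q=2$ bound the $H^1(\Psi(K))$-norm of the second term by $Cp^{d+2}\|u-v_1\|_{H^1(\Psi(\widetilde K))}$. The sets $\widetilde K$ have bounded overlap. By (\ref{eq:v1}), these terms contribute at most $Cp^{d+2}e^{-bL}$ in total.

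For the first term, iteration of (\ref{eq:omega}) gives $\omega(\sigma)\gtrsim e^{-C|\sigma|}$. Corollary~\ref{cor:analytic} and Sobolev's embedding on unit balls in the variable $\sigma$ then yield
\[
|\partial^\alpha_\sigma U(\sigma)|\le e^{C|\sigma|}C^{|\alpha|+1}\alpha! .
\]
On $\widetilde K$ we have $|\sigma|\lesssim L$, and the length of $\widetilde I_j$ is comparable to its distance from $\mathbb Z$. After $\widetilde K$ is scaled to the unit cube, $U$ therefore extends holomorphically to a fixed complex neighborhood, with bound $2^{CL}$. Hence there is a polynomial $q_K$ of degree $p$ in each variable with
\[
\|U-q_K\|_{W^{1,\infty}(\widetilde K)}\lesssim2^{CL}e^{-b_0p},
\]
where $b_0>0$ and $C$ do not depend on $K$, $L$, or $p$.

We have $\Pi q_K=q_K$ on $K$. Also $w_j\gtrsim2^{-CL}$ on $K$, by iterating Proposition~\ref{prop:metric}(a) from the center of the cell. By (\ref{eq:stab}) and (\ref{eq:grad}), the $W^{1,\infty}(\Psi(K))$-norm of the first term is at most $Cp^{d+2}2^{CL}e^{-b_0p}$. For $p=\mu L$ with $\mu$ large, this is $O(e^{-L})$. Adding the contributions proves the theorem. \qed

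\section{An extension to Maxwell's equations}\label{sec:maxwell}
The proof of Theorem~\ref{thm:shift} uses only the transformation rule (\ref{eq:B}). Let now $d=3$ and $\D v=(v,\curl v)$, and pose (\ref{eq:problem}) in $H_0(\curl,\Omega)$. The time-harmonic Maxwell system corresponds to $A=\operatorname{diag}(-k^2\varepsilon,\mu^{-1})$.

\begin{theorem}
Let $A$ be bounded and definable, with entries in $\F$, and assume that $a$ induces an isomorphism from $H_0(\curl,\Omega)$ onto its dual. Then the estimates of Theorem~\ref{thm:shift} and Corollary~\ref{cor:analytic} hold with $\|Z^\alpha u\|_{L^2(\Omega)}+\|Z^\alpha\curl u\|_{L^2(\Omega)}$ in place of $\|Z^\alpha u\|_{H^1(\Omega)}$.
\end{theorem}

\begin{proof}
Put $T_tv=P_t^\top(v\circ\Phi_t)=\sum_i(v_i\circ\Phi_t)\nabla\Phi_{t,i}$. For $v\in C_0^\infty(\Omega)^3$, this field has compact support in $\Omega$, and
\[
\curl T_tv=\sum_i\nabla(v_i\circ\Phi_t)\times\nabla\Phi_{t,i}=J_tP_t^{-1}(\curl v)\circ\Phi_t .
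\]
By density, $T_t$ is an automorphism of $H_0(\curl,\Omega)$, and (\ref{eq:B}) holds with $B_t=\operatorname{diag}(P_t^{-\top},J_t^{-1}P_t)$. The arguments of Section~\ref{sec:shift} now bound the Taylor coefficients of $t\mapsto T_tu$ in $H(\curl,\Omega)$. Since $B_t$ is analytic with values in $L^\infty$, one more application of the Leibniz rule to (\ref{eq:B}) bounds the Taylor coefficients $Z^\alpha\D u/\alpha!$ of $t\mapsto(\D u)\circ\Phi_t$ in $L^2(\Omega)$.
\end{proof}

\appendix
\section{Approximation by Lipschitz functions}

\begin{lemma}\label{lem:lipschitz}
Under the hypotheses of Theorem~\ref{thm:hp} there are $b,C>0$ such that for every $\Lambda\ge1$ there is $v\in W^{1,\infty}(\R^d;\R^\ell)$ with
\[
\|v\|_{W^{1,\infty}(\R^d)}\le\Lambda,\qquad v=0\ \text{ on }(\Gamma_D)_{1/\Lambda},\qquad\|u-v\|_{H^1(\Omega)}\le C\Lambda^{-b}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1 (thickness of $\Gamma_D$):} We find a compact definable set $\Sigma$ with $\dim\Sigma\le d-3$ and an exponent $N\ge1$ such that, for small $\delta$, the Hausdorff content satisfies
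\begin{equation}\label{eq:thick}
\mathcal H^{d-1}_\infty(\Gamma_D\cap B_r(x))\gtrsim r^{d-1}\qquad\text{for }x\in\Gamma_D\setminus\Sigma_\delta,\ r\le\delta^N .
\end{equation}
In case (c) we take $\Sigma=\emptyset$. Otherwise, apply Proposition~\ref{prop:recap}(iii) to $\Gamma_D$ and parametrize the hypersurfaces by bi-Lipschitz maps $G_k$ as before. Let $Y_k\subset\R^{d-1}$ be the interior of $G_k^{-1}(\Gamma_D)$. Since $\Gamma_D$ is the closure of its $(d-1)$-dimensional part, $\Gamma_D=\bigcup_kG_k(\overline{Y_k})$.

Outside a closed definable set $\Sigma^k\subset\partial Y_k$ of dimension at most $d-3$, the set $\partial Y_k$ is an analytic hypersurface of $\R^{d-1}$, and $Y_k$ locally contains at least one side of it. Let $\varrho_k(\delta)$ be the supremum of all $\varrho\le1$ with the following property: for $r\le\varrho$ and $y\in\overline{Y_k}$ with $\dist(y,\Sigma^k)\ge\delta$, the set $Y_k\cap B_r(y)$ contains a ball of radius $r/10$. The function $\varrho_k$ is definable, and it is positive by compactness. So it is bounded below by a power of $\delta$. This gives (\ref{eq:thick}) with $\Sigma=\bigcup_kG_k(\Sigma^k)$.

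\emph{Step 2 (higher integrability):} Let $B$ be a ball of radius $r\le c\delta^N$ centered outside $\Sigma_{2\delta}$. Put $u_B=0$ if $2B$ meets $\Gamma_D$, and let $u_B$ be the mean of $u$ over $2B\cap\Omega$ otherwise. There are $s\in(1,2)$ and $\theta>2$, independent of $\delta$, such that
\begin{equation}\label{eq:poincare}
\|u-u_B\|_{L^2(2B\cap\Omega)}\lesssim r^{1+d/2-d/s}\|\nabla u\|_{L^s(\theta B\cap\Omega)} .
\end{equation}
If $2B$ meets $\Gamma_D$, this is the Sobolev--Poincar\'e inequality for functions vanishing on a set that satisfies (\ref{eq:thick}), \cite{Maz}. Otherwise it is the usual Sobolev--Poincar\'e inequality. In case (a) both are applied to the zero extension of $u$. Note that in this case a ball missing $\Gamma_D$ is either disjoint from $\Omega$ or contained in $\Omega$ up to a set of dimension $d-2$.

Test (\ref{eq:problem}) with $\chi_B^2(u-u_B)$, where $\chi_B$ is a cut-off function for $B$ supported in $2B$. Coercivity and (\ref{eq:poincare}) give
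\[
r^{-d}\int_{B\cap\Omega}|\nabla u|^2\lesssim\Big(r^{-d}\int_{\theta B\cap\Omega}|\nabla u|^s\Big)^{2/s}+r^{-d}\int_{\theta B\cap\Omega}(|u|^2+|f|^2).
\]
The function $f$ is bounded, and $u\in L^q(\Omega)$ for some $q>2$ by Sobolev's embedding. Gehring's lemma \cite[Chap.~V]{Gia} and a covering by balls of radius $c\delta^N$ yield $q>2$ and $N_1$, independent of $\delta$, with
\begin{equation}\label{eq:meyers}
\|u\|_{W^{1,q}(\Omega\setminus\Sigma_{3\delta})}\lesssim\delta^{-N_1}.
\end{equation}

\emph{Step 3 (cutting off near $\Sigma$):} Let $\chi$ vanish on $\Sigma_{4\delta}$ and equal $1$ outside $\Sigma_{5\delta}$, with $|\nabla\chi|\lesssim\delta^{-1}$. In case (c), $\chi\equiv1$. In cases (a) and (b) the equation is scalar, and $u$ is bounded by the De Giorgi--Moser estimate. (The proof of \cite[Thm.~8.15]{GT} applies, since Sobolev's inequality holds on $H^1_D(\Omega)$.) Testing with $\chi_1^2u$, where $\chi_1$ is a cut-off function for $\Sigma_{5\delta}$ supported in $\Sigma_{6\delta}$, gives
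\[
\|u-\chi u\|^2_{H^1(\Omega)}\lesssim\delta^{-2}|\Sigma_{6\delta}|\lesssim\delta .
\]

\emph{Step 4 (cutting off near $\Gamma_D$):} Let $\epsilon=\delta^{N_2}$ with $N_2>N$. Let $\zeta$ vanish on $(\Gamma_D)_\epsilon$ and equal $1$ outside $(\Gamma_D)_{2\epsilon}$, with $|\nabla\zeta|\lesssim\epsilon^{-1}$. Apply (\ref{eq:poincare}) on balls of radius comparable to $\epsilon$ centered on $\Gamma_D$. With H\"older's inequality, (\ref{eq:meyers}), and $|(\Gamma_D)_{C\epsilon}|\lesssim\epsilon$, we obtain
\[
\|(1-\zeta)\chi u\|_{H^1(\Omega)}\lesssim\|u\|_{H^1((\Omega\cap(\Gamma_D)_{C\epsilon})\setminus\Sigma_{3\delta})}\lesssim\epsilon^{1/2-1/q}\delta^{-N_1}.
\]
For large $N_2$ this is $O(\delta^{1/2})$. The function $\tilde u=\zeta\chi u$ extends to $W^{1,q}(\R^d)$ with norm $O(\delta^{-N_3})$ for some $N_3$. We extend by zero in case (a), and use an extension operator for Lipschitz domains otherwise.

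\emph{Step 5 (Lipschitz truncation):} For $M>0$ there is $v'$ with $\|v'\|_{W^{1,\infty}}\lesssim M$ that agrees with $\tilde u$ outside a set of measure at most $CM^{-q}\|\tilde u\|^q_{W^{1,q}}$, \cite[Sec.~6.6]{EG}. By H\"older's inequality,
\[
\|\tilde u-v'\|_{H^1(\R^d)}\lesssim M^{1-q/2}\delta^{-qN_3/2}.
\]
Put $v=\zeta'v'$, where $\zeta'$ vanishes on $(\Gamma_D)_{\epsilon/2}$, equals $1$ outside $(\Gamma_D)_\epsilon$, and satisfies $|\nabla\zeta'|\lesssim\epsilon^{-1}$. Then $\tilde u-v=\zeta'(\tilde u-v')$ in $\Omega$. Choosing $M=\delta^{-N_4}$ with $N_4$ large gives
\[
\|u-v\|_{H^1(\Omega)}\lesssim\delta^{1/2},\qquad\|v\|_{W^{1,\infty}}\lesssim\delta^{-N_2-N_4}.
\]
For large $\Lambda$, take $\delta=\Lambda^{-1/(N_2+N_4+1)}$. For bounded $\Lambda$, take $v=0$.
\end{proof}

\end{document}
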